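# The Coulomb rate is the threshold for absolutely continuous spectrum in dimensions $d\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast a potential on $\mathbb R^d$, $d\ge2$, must decay to preserve the absolutely continuous spectrum of the Laplacian, with no assumption on derivatives, sign or oscillation. If $V=o(|x|^{-1})$, the positive spectrum of $-\Delta+V$ is always purely absolutely continuous. For every $a>0$, it is purely singular continuous for a generic smooth $V=o(|x|^{-1}\log^a|x|)$. Thus the critical decay exponent is $1$, whereas on the line it is $1/2$.

## 1. Introduction

Güneysu and Keller [GK] proved that the absolutely continuous (a.c.) spectrum of a weighted graph is stable under summable changes of the weights. The question behind such criteria is how far beyond summability stability persists. We answer it for the basic multidimensional model
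$$H_V=-\Delta+V\quad\text{on }L^2(\mathbb R^d),\qquad d\ge2,$$
with $V$ real, bounded and decaying. The essential spectrum is then $[0,\infty)$.

### Previous results

* If $V=O(|x|^{-\gamma})$ with $\gamma>1$, the positive spectrum is purely a.c. (Agmon, Kato, Kuroda; see [Ag, RS]). If $V=o(|x|^{-1})$, there are no positive eigenvalues (Kato [Ka]).
* On the line, the a.c. spectrum survives for $\gamma>1/2$ (Christ–Kiselev [CK], Remling [Re]), and even for $V\in L^2$ (Deift–Killip [DK]). It is pure if $V=o(|x|^{-1})$ [Re]. Any decay slower than $O(|x|^{-1})$ permits singular continuous spectrum embedded in it (Kiselev [Ki]).
* Simon [S2] conjectured that the a.c. spectrum survives in every dimension if $\int|x|^{1-d}V^2<\infty$, and so for $\gamma>1/2$. Positive results assumed additional structure, such as oscillation, angular regularity or sparseness, or held for almost every coupling constant. Denisov's survey [De] notes that nothing was known even for $\gamma$ just below $1$.
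* Becker and Yang [BY] recently disproved the integral form of the conjecture. For each $s<1/3$ they construct $V\ge0$ with $\int|x|^{1-d+s}V^2<\infty$ and pure point spectrum. Their reflecting barriers do not decay at infinity, so the problem of pointwise decay remained open.

### New results

**Theorem A.** *There is an absolute constant $C_0$ with the following property. If $V\in L^\infty(\mathbb R^d)$ is real and $\Lambda=\limsup_{|x|\to\infty}|x||V(x)|<\infty$, then the spectrum of $H_V$ in $(C_0\Lambda^2,\infty)$ is purely absolutely continuous.*

Put $g_a(x)=(1+|x|)^{-1}\log^a(e+|x|)$. Let $X_a$ be the space of real smooth $V$ with $V/g_a\to0$ at infinity. The norm $\sup|V|/g_a$, together with the $C^m$ norms on balls, makes $X_a$ a Fréchet space in which $C_c^\infty$ is dense.

**Theorem B.** *Let $d\ge2$ and $a>0$. For a dense $G_\delta$ set of $V\in X_a$, the operator $H_V$ has no absolutely continuous spectrum and no positive eigenvalues.*

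So the spectrum in $(0,\infty)$ is purely a.c. for every $V\in X_a$ if $a\le0$, and purely singular continuous for generic $V\in X_a$ if $a>0$. In particular, the pointwise form of Simon's conjecture fails for every $\gamma<1$.

The potentials in Theorem B satisfy $\int|x|^{1-d+s}V^2<\infty$ for all $0\le s<1$. This range is optimal up to the endpoint, since wave operators exist when $s>1$ [Ku].

Unlike [BY], we do not obtain pure point spectrum or a nonnegative potential. Our construction uses the rotation invariance of $\Delta$, and we do not settle the corresponding question on $\mathbb Z^d$.

Throughout, $n=d-1$ and $B_r=\{|x|<r\}$. We fix a smooth $\psi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Section 2 is independent of the later sections, and its notation is local.

## 2. Proof of Theorem A

We prove integrated local decay for the wave equation. The multiplier combines Morawetz's method, the $r^p$-weights of Dafermos–Rodnianski [DR], and a weight in $t-r$ as in Alinhac [Al].

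### 2.1. Setup

Write $H=H_V$ and $r=|x|$. Replacing $V$ by $\lambda^{-2}V(\cdot/\lambda)$ divides $\Lambda$ by $\lambda$ and energies by $\lambda^2$. It therefore suffices to find an absolute $\varepsilon_0\le1/8$ such that $\Lambda<\varepsilon_0$ implies purely a.c. spectrum in $(1,4)$.

Fix $f\in C_c^\infty(\mathbb R^d)$ and a real $\chi\in C_c^\infty((1,4))$. Put
$$u(t)=e^{-it\sqrt H}\chi(H)f,\qquad \tilde V=V+\frac{n(n-2)}{4r^2}.$$
Then $u_{tt}+Hu=0$, and each $\partial_t^ju$ is bounded in the Sobolev space $H^2$. Moreover, each $\langle x\rangle^m\partial_t^ju$ is continuous in $H^2$, because $C_c^\infty$ functions of $H$ preserve polynomially weighted spaces. This justifies the integrations by parts below.

Take $r_0\ge1$ so large that $\operatorname{supp}f\subset B_{r_0}$ and $|V|,|\tilde V|\le\varepsilon_0/r$ for $r\ge r_0$. We will show that
$$\mathcal K(T)=\int_0^T\!\!\int_{B_{3r_0}}|u|^2$$
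is bounded. Then $\langle f,u(t)\rangle$ lies in $L^2(0,\infty)$, hence in $L^2(\mathbb R)$ by conjugation symmetry. By Plancherel, $\chi\,d\mu_f$ is a.c., where $\mu_f$ is the spectral measure of $f$. Since $f$ and $\chi$ are arbitrary, this proves the theorem.

In this section $C$ denotes absolute constants. Constants written $C'$ or $O(\cdot)$ may depend on all the data, but not on $T$.

The time frequencies of $u$ lie in $[1,2]$. Hence any two functions $v_1,v_2$ among $u,u_t,u_{tt}$ satisfy $v_1=\kappa*_tv_2$ with a fixed Schwartz kernel $\kappa$. Suppose $m(t,x)\ge0$ is bounded and $m(t,x)\le(1+|t-t'|)^4m(t',x)$ for $t,t'\ge0$. Then Cauchy–Schwarz gives
$$\int_0^T\!\!\int m|v_1|^2\le C\int_0^T\!\!\int m|v_2|^2+O(1).\tag{2.1}$$
Here the times outside $[0,T]$ contribute $O(\int|s\kappa(s)|\,ds)$. Combining (2.1) with the interior elliptic estimate for $Hu=-u_{tt}$ gives
$$\int_0^T\!\!\int_{B_{2r_0}}\big(|u|^2+|u_t|^2+|\nabla u|^2\big)\le C'(1+\mathcal K(T)).\tag{2.2}$$

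### 2.2. The multiplier

Let $L_\pm=\partial_t\pm\partial_r$, and put
$$U=r_0+|t-r|,\qquad y=r/U,\qquad s=\operatorname{sgn}(t-r).$$
Let $\gamma=1/4$ where $t>r$ and $\gamma=1$ where $t<r$. Define the locally Lipschitz functions
$$G=(U/r_0)^\gamma,\qquad A=G\,\mathfrak a(y),\qquad c=G\,\mathfrak c(y),$$
where
$$\mathfrak a(y)=y^{1/4}+y^{3/4},\qquad \mathfrak c(y)=\frac1{12(1+y^{1/4})}.$$
Near the origin we modify them: multiply $A$ by $\psi(r/r_0-1)$, and replace $r$ by $\max(r,r_0)$ in $c$. On $\{r\le2r_0,\ t\ge0\}$, the function $A$ and the first derivatives of $A$ and $c$ are then bounded, and $c=O((1+t)^{1/4})$.

For $r>2r_0$ define
$$w=\frac GU\,y^{-3/4}(1+y^{1/4})^{-2}.$$
If $t>r$, then $w=r_0^{-1/4}r^{-3/4}(1+y^{1/4})^{-2}$. If $0\le t<r$, then $G/U=1/r_0$ and $y\ge1/2$. Thus $w$ is bounded. Since $|\partial_t\log w|\le2/U$, estimate (2.1) applies to $m=w1_{r>2r_0}$.

For any function $\mathfrak f$,
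$$L_+(G\mathfrak f(y))=\frac GU\mathfrak f',\qquad \partial_t(G\mathfrak f(y))=s\frac GU(\gamma\mathfrak f-y\mathfrak f').$$
We also have
$$2s(y\mathfrak a'-\gamma\mathfrak a)\ge\tfrac12y^{3/4},\qquad \mathfrak a'\ge\tfrac14y^{-3/4},\qquad |y\mathfrak c'|\le\mathfrak c/4.$$
Using $L_-=2\partial_t-L_+$, we obtain for $r>2r_0$
$$\begin{aligned}
P&:=-L_-(A+c)\ge\frac G{8U}(y^{-3/4}+y^{3/4})\ge\frac w8,\\
N&:=-L_+c=\frac w{48},\\
S&:=\frac{2A}r-L_+A-2c_t\ge\frac GU\Big(\frac54y^{-1/4}-\frac52\mathfrak c\Big)\ge0.
\end{aligned}$$
The same formulas give
$$\frac{A^2}{r^2}\le CPw,\qquad \frac{|c_t|+|c_r|}r\le Cw\frac{1+y}r\le\frac{Cw}{r_0},\qquad \frac cr\le C(1+t)^{1/4}w.\tag{2.3}$$

Let $D_\pm u=r^{-n/2}L_\pm(r^{n/2}u)$, and let $\nabla^\perp$ be the part of the gradient tangent to spheres. Put $e=|u_t|^2+|\nabla u|^2+V|u|^2$ and
$$\mathcal E(t)=\int\Big[A\big(|D_+u|^2+|\nabla^\perp u|^2\big)+2ce\Big]dx.$$
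The function $\varphi=r^{n/2}u$ solves $L_-L_+\varphi-r^{-2}\Delta_{S^n}\varphi+\tilde V\varphi=0$. Multiply this equation by $2AL_+\bar\varphi$, take real parts, and integrate in $dr\,d\omega$. For the term $2ce$, use $\partial_te=2\operatorname{Re}\operatorname{div}(\bar u_t\nabla u)$. The result is
$$\begin{aligned}
-\mathcal E'={}&\int_{r>2r_0}\Big[P|D_+u|^2+N|D_-u|^2+S|\nabla^\perp u|^2+2A\tilde V\operatorname{Re}(\bar uD_+u)+\mathcal R\Big]\\
&+O\Big(\int_{B_{2r_0}}|u|^2+|u_t|^2+|\nabla u|^2\Big).
\end{aligned}\tag{2.4}$$
The remainder $\mathcal R$ consists of $-2c_tV|u|^2$ and the terms produced by replacing $u_r$ with $u_r+nu/(2r)$. Hence
$$|\mathcal R|\le C_d\,\frac{|c_t|+|c_r|}{r}\big(|D_+u|^2+|D_-u|^2+|u|^2\big).$$
By (2.3), the term containing $\tilde V$ is at most $\frac12P|D_+u|^2+C\varepsilon_0^2w|u|^2$ in modulus. Also $|D_+u|^2+|D_-u|^2\ge2|u_t|^2$. So if $r_0$ was chosen large in terms of $d$ and $\varepsilon_0$, the bracket in (2.4) is at least
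$$\tfrac1{48}w|u_t|^2-C\varepsilon_0^2w|u|^2.$$

Put
$$Z(T)=\mathcal K(T)+\int_0^T\!\!\int_{r>2r_0}w|u|^2.$$
The bounds on $c$ give
$$-\mathcal E(T)\le2\int c|V||u(T)|^2\le C'(1+T)^{1/4}Z'(T).$$
Integrate (2.4) over $[0,T]$, and apply (2.2) and (2.1) with $v_1=u$, $v_2=u_t$. If the absolute constant $\varepsilon_0$ is small enough, the negative term is absorbed, and
$$Z(T)\le C'\big(1+\mathcal K(T)+(1+T)^{1/4}Z'(T)\big).\tag{2.5}$$

### 2.3. The compact region

The next lemma is a form of Kato's growth theorem [Ka]. We include the classical proof (compare [RS, §XIII.13]).

**Lemma 2.1.** *Let $k\ge1/2$. If $v\in H^2_{\rm loc}$ solves $(H-k^2)v=0$ and $\int\langle x\rangle^{-3/4}|v|^2<\infty$, then $v=0$.*

*Proof.* View $\varphi=r^{n/2}v$ as a function of $r$ with values in $L^2(S^n)$. Interior estimates give
$$\int_1^\infty r^{-3/4}(\|\varphi\|^2+\|\varphi'\|^2)\,dr<\infty.\tag{2.6}$$
Let $F=\|\varphi'\|^2+k^2\|\varphi\|^2-r^{-2}\|\nabla_\omega\varphi\|^2$. Then
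$$F'=2\operatorname{Re}\langle\tilde V\varphi,\varphi'\rangle+2r^{-3}\|\nabla_\omega\varphi\|^2.$$
Since $\varepsilon_0\le k/4$, we have $(r^{1/4}F)'\ge0$ for $r\ge r_0$. So (2.6) forces $F\le0$ there.

Suppose $\varphi(r_1)\ne0$ for some $r_1\ge r_0$. Put $\varphi_m=r^m\varphi$ and
$$F_m=\|\varphi_m'\|^2+\Big(k^2-\frac{k^2r_1}r+\frac{m(m+1)}{r^2}\Big)\|\varphi_m\|^2-\frac{\|\nabla_\omega\varphi_m\|^2}{r^2}.$$
The equation gives
$$\frac{(r^2F_m)'}{2r}=(2m+1)\|\varphi_m'\|^2+k^2\Big(1-\frac{r_1}{2r}\Big)\|\varphi_m\|^2+\operatorname{Re}\langle(r\tilde V-k^2r_1)\varphi_m,\varphi_m'\rangle.$$
For large $m$ this is nonnegative on $[r_1,\infty)$, and $F_m(r_1)>0$. Thus for $r\ge r_1$,
$$0<r^{-2m}F_m=F+\frac mr(\|\varphi\|^2)'+\Big(\frac{m(2m+1)}{r^2}-\frac{k^2r_1}r\Big)\|\varphi\|^2.$$
So $\|\varphi\|^2$ is eventually strictly increasing, which contradicts (2.6). Hence $v=0$ outside $B_{r_0}$, and $v=0$ by unique continuation. ∎

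Consequently, for every $\eta>0$ there are $\rho$ and $C_\eta$ such that, for all $v\in H^2$ and $k\in[1/2,3]$,
$$\int_{B_{3r_0}}|v|^2\le\eta\int_{B_\rho}\langle x\rangle^{-3/4}|v|^2+C_\eta\|(H-k^2)v\|^2.\tag{2.7}$$
Otherwise, take counterexamples for $\rho=C_\eta=j\to\infty$, normalized in $L^2(B_{3r_0})$. Interior estimates and Rellich's theorem give a nonzero limit, which contradicts Lemma 2.1.

Let $\zeta(t)=\psi(t+1)\psi(T+1-t)$ and $v_k=\int e^{ikt}\zeta u\,dt$. Then $(H-k^2)v_k$ is the Fourier transform of $\zeta''u+2\zeta'u_t$, so
$$\int\|(H-k^2)v_k\|^2dk=O(1).$$
Likewise, $i(\sqrt H-k)v_k$ is the transform of $\zeta'u$. Therefore $\int_{k\notin[1/2,3]}\|v_k\|^2dk=O(1)$.

Apply (2.7) to $v_k$ and use Plancherel. For $2r_0<r<\rho$ and $t\ge2\rho$ we have $w\ge\frac14r_0^{-1/4}r^{-3/4}$. This gives
$$\mathcal K(T)\le C'\eta Z(T)+C'_\eta,$$
with $C'$ independent of $\eta$. For small $\eta$, (2.5) becomes
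$$Z\le C'+C'(1+T)^{1/4}Z'.$$
If $Z$ ever exceeded $C'$, it would grow at least like $\exp(cT^{3/4})$ with $c>0$. But $Z(T)=O(T)$. So $Z$, and with it $\mathcal K$, is bounded. Theorem A is proved. ∎

## 3. Theorem B follows from the existence of mirrors

Fix $a>0$ and a compact interval $I=[k_-,k_+]\subset(0,\infty)$.

### 3.1. The spectral density as a seminorm

Let $V$ be real, bounded and compactly supported. By the limiting absorption principle [Ag, Ka], the boundary values $(H_V-k^2\mp i0)^{-1}$ exist as operators on $L^2(B)$ for each ball $B$, and are continuous in $k>0$. For compactly supported $h\in L^2$ put
$$[h]_k^2=\pi^{-1}\operatorname{Im}\langle h,(H_V-k^2-i0)^{-1}h\rangle.$$
This is the spectral density of $h$ at $k^2$, and $[\cdot]_k$ is a seminorm. The spectral theorem gives
$$\int_0^\infty[h]_k^2\,2k\,dk\le\|h\|^2,\qquad[(H_V-k^2)u]_k=0\quad\text{for compactly supported }u\in H^2.\tag{3.1}$$
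For a family $e=(e_k)_{k\in I}$ supported in a fixed ball, let $\mathcal N(e)^2=\int_I[e_k]_k^2\,dk$. Multiplying $e_k$ by a bounded scalar function of $k$ increases $\mathcal N$ by at most its supremum norm, however rapidly that function oscillates.

**Lemma 3.1.** *The following hold with constants independent of $V$.*

*(a) For $T\ge1$, $\ \mathcal N(e)\le C_IT^{1/2}\sup_k\big(\|e_k\|+T^{-1}\|\partial_ke_k\|\big)$.*

*(b) For each ball $B$ there is a function $m$ with $\|m\|_{L^2(I)}\le C_{I,B}$ such that $[h]_k\le m(k)\|h\|_{H^d}$ for all $h\in H_0^d(B)$.*

*Proof.* (a) Divide $I$ into $O(T)$ intervals $J=[k_0,k_1]$ of length at most $1/T$. For $k\in J$,
$$[e_k]_k\le[e_{k_0}]_k+\int_J[\partial_te_t]_k\,dt.$$
Take $L^2(J)$ norms using (3.1), and sum the squares over $J$.

(b) Take $m(k)^2=\sum_j[h_j]_k^2$, where $(h_j)$ is an orthonormal basis of $H^d_0(B)$. The embedding into $L^2$ is Hilbert–Schmidt, so (3.1) applies. ∎

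### 3.2. Mirrors

Fix an orthonormal basis of real spherical harmonics. For a basis element $Y$ of degree $l$, put $\nu=l+d/2-1$ and $\delta_l=(2l+n)\pi/4$, and let
$$\mathfrak h_l(t)=e^{i\delta_l}(\pi t/2)^{1/2}H^{(1)}_\nu(t)=e^{it}(1+O(t^{-1})).$$
This asymptotic formula may be differentiated. The standing wave
$$\Phi_{Y,k,\alpha}(x)=|x|^{-n/2}\operatorname{Re}\big(e^{i\alpha}\mathfrak h_l(k|x|)\big)Y(x/|x|)$$
solves $(-\Delta-k^2)\Phi=0$ for $x\ne0$.

**Proposition 3.2.** *Let $L,\varepsilon,\rho_1,R_1>0$. There exist*

* *a real compactly supported $W$ with $|W|\le\varepsilon g_a$ and $W=0$ on $B_{\rho_1}$,*
* *a number $R\ge R_1$ and a function $\alpha\in C^1(I)$ with $R/2\le-\alpha'\le2R$,*
* *functions $U_{Y,k}\in C^\infty(\mathbb R^d\setminus\{0\})$, for $\deg Y\le L$ and $k\in I$, vanishing outside a fixed ball and equal to $\Phi_{Y,k,\alpha(k)}$ on $B_{\rho_1}\setminus\{0\}$,*

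*such that the errors $e_{Y,k}=(-\Delta+W-k^2)U_{Y,k}$, computed on $x\neq0$, satisfy $\mathcal N(e_Y)\le\varepsilon$ for every choice of $V$ in §3.1.*

We prove this in Section 4.

### 3.3. Proof of Theorem B

For $f\in C_c^\infty$, let $\mu$ be the spectral measure of $f$ for $H_V$, and let $\mu'$ be the density of its a.c. part. With $J=[k_-^2,k_+^2]$, put
$$\mathcal M_{f,I}(V)=\int_J\min(1,\mu')\,dE=\inf_{\phi\in C_c(\mathbb R;[0,1])}\Big(\int\phi\,d\mu+\int_J(1-\phi)\,dE\Big).$$
To see the equality, approximate the indicator of $\{E\in J:\mu'<1\}$ with a null set carrying the singular part removed. Bounded a.e. convergence of potentials implies weak convergence of spectral measures. So $\mathcal M_{f,I}$ is upper semicontinuous under such convergence, and $\{\mathcal M_{f,I}<\eta\}$ is open in $X_a$.

We show that these sets are dense. Fix $\eta>0$, a real $V_0\in C_c^\infty$, and a ball $B=B_{\rho_0}$ containing the supports of $V_0$ and $f$.

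**Step 1: standing-wave solutions.** Let $G_k^\pm=(-\Delta-k^2\mp i0)^{-1}$ and $\mathcal Pu(x)=u(-x)$. For $\zeta\ne\pm1$ put
$$G_{k,\zeta}=(1-\zeta\mathcal P)^{-1}(G_k^--\zeta\mathcal PG_k^+).$$
This is a right inverse of $-\Delta-k^2$. For $h\in L^2(B)$, the $Y$-components of $G^+_kh$ and $G_k^-h$ outside $B$ are the same multiple of
$$ie^{-i\delta_l}|x|^{-n/2}\mathfrak h_l(k|x|)$$
and of its complex conjugate, respectively. Note that $e^{2i\delta_l}=(-1)^li^n$. So for $\zeta=i^ne^{2i\alpha}$, each $Y$-component of $G_{k,\zeta}h$ outside $B$ is a multiple of $\Phi_{Y,k,\alpha}$.

The operator $V_0G_{k,\zeta}$ on $L^2(B)$ is compact, continuous in $(k,\zeta)$, and holomorphic in $\zeta$. At $\zeta=0$ the operator $1+V_0G_{k,\zeta}$ is invertible, by limiting absorption. By the analytic Fredholm theorem, for each $k$ it is invertible outside a countable set of $\zeta$.

Call $(k,\alpha)\in I\times\mathbb R/2\pi\mathbb Z$ *bad* if $\zeta=i^ne^{2i\alpha}$ equals $\pm1$ or invertibility fails. The bad set is compact and has measure zero. Cover it by finitely many open rectangles of total area less than $\eta$. Let $\mathcal G$ be the compact complement of their union.

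For $(k,\alpha)\in\mathcal G$, the function $u=G_{k,\zeta}(1+V_0G_{k,\zeta})^{-1}f$ solves $(H_{V_0}-k^2)u=f$. Outside $B$ it has the form
$$u=\sum_Yc_Y(k,\alpha)\Phi_{Y,k,\alpha}.$$
Each $c_Y$, and each local Sobolev norm of $u$, is bounded on $\mathcal G$.

Let $\chi=\psi(|x|-\rho_0-1)$, and let $\Pi_L$ be the projection onto harmonics of degree at most $L$. By these bounds, we can fix $L$ so that
$$h_{k,\alpha}=[\Delta,\chi](1-\Pi_L)u$$
has $H^d$ norm at most $\eta$ throughout $\mathcal G$. It is supported in $B_{\rho_0+3}$.

**Step 2: closing the cavity.** Apply Proposition 3.2 with this $L$ and with $\rho_1\ge\rho_0+3$. For a rectangle $I'\times J'$, the bounds on $\alpha'$ give
$$|\{k\in I':\alpha(k)\in J'\}|\le|I'||J'|+O(1/R).$$
So for large $R_1$ we have $(k,\alpha(k))\in\mathcal G$ outside a set of $k$ of measure $2\eta$. For such $k$, the function
$$\Psi=(1-\chi)u+\chi\sum_{\deg Y\le L}c_YU_{Y,k}$$
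is smooth and compactly supported, and
$$(H_{V_0+W}-k^2)\Psi=f+h_{k,\alpha(k)}+\sum_{\deg Y\le L}c_Ye_{Y,k}.$$
Use the seminorms for $V=V_0+W$. By (3.1) and Lemma 3.1(b),
$$[f]_k\le\eta\,m(k)+\sum_{\deg Y\le L}|c_Y|\,[e_{Y,k}]_k.$$
For all small $\varepsilon$, it follows that $\mathcal M_{f,I}(V_0+W)\le C_{I,B}(\eta+\eta^2)$.

By semicontinuity we may mollify $W$, at the cost of doubling this bound and the bound $|W|\le\varepsilon g_a$. Since $\eta$ and $\varepsilon$ are arbitrarily small and $\rho_1$ is arbitrarily large, density follows.

**Step 3: Baire's theorem.** Intersect the dense open sets $\{\mathcal M_{f,[1/j,j]}<1/j\}$ over $j\ge2$ and over a countable $L^2$-dense family of $f$. Every $V$ in the intersection has no a.c. spectrum.

By [S1, Theorem 1.1], the operators with no eigenvalue in a given closed set form a $G_\delta$ in any complete metric space of self-adjoint operators whose convergence implies strong resolvent convergence. Hence the $V\in X_a$ with no positive eigenvalue form a $G_\delta$. This set contains $C_c^\infty$ [Ka], so it is dense. Intersecting the two dense $G_\delta$ sets proves Theorem B. ∎

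## 4. Construction of the mirror

We cut an outgoing wave into narrow beams at radius $\rho$. Each beam is held in a guide whose transverse profile is a Wigner–von Neumann eigenfunction [NW], known in optics as a Bragg waveguide. The guide fixes a small transverse wave number $1/\sigma$, independent of the energy.

The stripes of the guide converge to an apex at distance $R\gg\rho$. Relative to this apex the beam has angular momentum $\ell=R/\sigma$. The centrifugal barrier therefore turns it back at all energies in $I$ at once. The potential only has to hold the beam together, which is why it can be so small.

Angular channels and compactly supported approximate solutions also appear in [BY], where the reflection is produced by potential barriers.

We choose $\tau$ small, then $\rho\ge\rho_1$ large, then $R\ge R_1$ large. Implicit constants may depend on $d,a,I,L,\varepsilon,\tau$, but not on $\rho$ or $R$. Put
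$$K(z)=(\log z)^{a/2},\qquad\sigma^2=\rho/K(\rho),\qquad\ell=R/\sigma.$$
Fix an integer $N\ge4/a$, so that $K^{-N}\le(\log z)^{-2}$.

### 4.1. One guide

Introduce the coordinates
$$x_1=R-r\cos\phi,\quad x_2=r\sin\phi,\quad z=R-r,\quad\xi_1=\ell\phi,\quad\xi_i=x_{i+1}/\sigma\ \ (2\le i\le n).$$
The map $\mathcal Jv=\sigma^{-n/2}(R/r)^{1/2}v$ is an isometry from $L^2(dz\,d\xi)$ to $L^2(dx)$, and
$$\mathcal J^{-1}(-\Delta-k^2)\mathcal J=-\partial_z^2-\kappa^2+\sum_{i=1}^np_i(-\partial_{\xi_i}^2-1).\tag{4.1}$$
Here $p_1=\ell^2/r^2$, $p_i=\sigma^{-2}$ for $i\ge2$, and
$$\kappa^2=\tilde k^2-\frac{\ell^2-1/4}{r^2},\qquad\tilde k^2=k^2-\frac{n-1}{\sigma^2}.$$
For $z\le R/2$ we have $p_i\asymp\sigma^{-2}$ and $\kappa=k+O(\sigma^{-2})$. Let $\kappa_0$ be the value of $\kappa$ at $z=\rho$.

**The width.** Choose a smooth $\mu\ge1$ on $[\rho-1,R]$ such that

* $\mu=1$ for $z\le2\rho$, and $\mu$ is constant for $z\ge R/3$;
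* $\mu\asymp z/(\sigma^2K(z))$, and $|(z\partial_z)^j\mu|\le C_j\mu$ for all $j$;
* $2\mu\le z/\rho$ wherever $\mu>1$.

For example, take $\mu=\mu_1(\hat z/(\sigma^2K(\hat z)))$ with $\hat z=R\mu_2(z/R)$ and fixed smooth nondecreasing $\mu_1,\mu_2$. Here $\mu_1=1$ for $t\le2$, $\mu_1\le t/2$ for $t\ge2$, and $\mu_1=t/2$ for $t\ge4$. Also $\mu_2(t)\le t$, with equality for $t\le1/4$, and $\mu_2$ is constant for $t\ge1/3$.

**The profile.** Let $s(\xi)=\int_0^\xi\cos^2=\frac\xi2+\frac14\sin2\xi$ and $s_1=s(1)<3/4$. Choose a smooth even $F$ with $\int F^2=1$ that is positive on $(-s_1,s_1)$, zero elsewhere, and equal to $\exp(-1/(s_1-|t|))$ just inside the endpoints. Since $\cos>0$ on $[-1,1]$, we can also arrange that $\gamma(\xi)=\cos\xi\,F(s(\xi))$ satisfies
$$\|\gamma-2^{-1/2}1_{[-1,1]}\|_2\le\tau.\tag{4.2}$$

From now on, $F$ and its derivatives are evaluated at $s(\xi)/\mu(z)$. On $|s(\xi)|<\mu s_1$ put
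$$B=\mu^{-1/2}F,\qquad A=B\cos\xi,\qquad q=-\frac{2\sin2\xi}\mu\frac{F'}F+\frac{\cos^4\xi}{\mu^2}\frac{F''}F,$$
and let $\mathcal A=-\partial_\xi^2-1+q$. Direct calculation gives
$$\mathcal AA=0,\qquad\int A^2d\xi=1.$$

Let $r_*=\ell/(4k_+)$. The guide and its untruncated potential are
$$\Omega=\{\rho-1\le z\le R-r_*,\ |s(\xi_i)|<\mu s_1\text{ for all }i\},\qquad Q=\sum_ip_i\,q(z,\xi_i).$$

On $\Omega$ we have $|\xi_i|<1$ where $\mu=1$. In general, $|\xi_i|\le2\mu s_1+\frac12<2\mu$. Hence $|\xi_i|\le\max(1,z/\rho)$ and $|\phi|\le\sigma/\rho$. Also $|x_{i+1}|\le\sigma|\xi_i|$ and $0\le x_1-z\le\sigma^2\xi_1^2/(2R)$. It follows that $|x|\asymp z$ on $\Omega$, and
$$\Omega\subset\mathcal C:=\Big\{x:\max_{i\ge2}|x_i|<\frac{\sigma x_1}{\rho-2}\Big\}.$$

### 4.2. Following the transverse mode

We use a superadiabatic iteration. In this subsection $\xi$ is a single variable and $z\le R/2$.

Let $D=1-|s(\xi)|/(\mu s_1)$. Call a function $G(k,z,\xi)$ on $\{D>0\}$ *moderate* if each of its iterated derivatives by $\partial_k,z\partial_z,\partial_\xi$ is bounded by $CD^{-C}$, with $C$ independent of $\rho$ and $R$.

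Moderate functions form an algebra. It contains $F^{(j)}/F$, $\mu q$, $z\partial_zB/B$, $\partial_\xi B/B$, $\kappa_0^{\pm1}$ and $\mu K/(zp_i)$.

For a weight $m(z)$, write $h\in\mathcal O(m)$ if $h=mBG$ with $G$ moderate and even in $\xi$. Such an $h$ extends smoothly by zero. The $\xi$-interval has length $O(\mu)$, so $\|D^{-j}h\|_{L^2(d\xi)}\lesssim m$ for each $j$.

**Lemma 4.1.** *If $h\in\mathcal O(1)$ and $\int Ah\,d\xi\equiv0$, then $\mathcal Au=h$ has a solution $u\in\mathcal O(\mu)$. It vanishes at those $z$ where $h$ vanishes identically.*

*Proof.* Write $h=BG$ and put $M=F^{-2}\int_0^\xi Ah$. The integrand is even with total integral zero. So $M$ is odd, and $M=-F^{-2}\int_\xi^\infty Ah$ for $\xi\ge0$.

Each derivative of $Ah$ is bounded by $C\mu^{-1}F^2D^{-C}$. Up to a constant factor, $F^2D^{-C}$ decreases in $|\xi|$. The interval of integration has length $O(\mu)$. Hence $M$ is moderate.

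Define
$$u=B\Big(-\mu M\sin\xi+\cos\xi\int_0^\xi\Big(G-2\frac{F'}FM\cos\Big)\sin\Big).$$
Since $D$ decreases in $|\xi|$, we have $u\in\mathcal O(\mu)$. From
$$\mu\,\partial_\xi M=\cos\xi\,\Big(G-2\frac{F'}FM\cos\xi\Big)$$
we get $\partial_\xi(u/A)=-\mu M/\cos^2\xi$ wherever $\cos\xi\ne0$. At such points,
$$\mathcal Au=-A^{-1}\partial_\xi\big(A^2\partial_\xi(u/A)\big)=A^{-1}\partial_\xi(F^2M)=h.$$
The identity extends to the zeros of $\cos\xi$ by continuity. ∎

**Lemma 4.2.** *For each $i$ there is a function $v_i=e^{\vartheta_i(k,z)}(A+u)$, with $u\in\mathcal O(1/K)$, such that*
$$(p_i\mathcal A-2\mathrm i\kappa_0\partial_z)v_i=e^{\vartheta_i}h,\qquad h\in\mathcal O(z^{-1}K^{-N}).$$
*Here $z\partial_z\vartheta_i$ is moderate, $\vartheta_i(k,\rho)=0$, $|\operatorname{Re}\vartheta_i|\lesssim1$ and $|\partial_k\vartheta_i|\lesssim\log z$. The functions $u$, $h$ and $\partial_z\vartheta_i$ vanish for $z\le2\rho$ and for $z\ge R/3$.*

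*Proof.* We construct $u_j\in\mathcal O(1/K)$ and $\lambda_j(k,z)$, with $z\lambda_j$ moderate, such that
$$h_j:=\big(p_i\mathcal A-2\mathrm i\kappa_0(\partial_z+\lambda_j)\big)(A+u_j)\in\mathcal O(z^{-1}K^{-j}).$$
Start with $u_0=\lambda_0=0$. Given $h_j$, let $c=\int Ah_j\,d\xi$. By Lemma 4.1, the equation $p_i\mathcal A\tilde u=cA-h_j$ has a solution $\tilde u\in\mathcal O(K^{-j-1})$. Put $u_{j+1}=u_j+\tilde u$ and $\lambda_{j+1}=\lambda_j+c/(2\mathrm i\kappa_0)$. Then
$$h_{j+1}=-2\mathrm i\kappa_0(\partial_z+\lambda_j)\tilde u-cu_{j+1}\in\mathcal O(z^{-1}K^{-j-1}).$$
All these corrections vanish on intervals where $\mu$ is constant.

Take $u=u_N$, $h=h_N$ and $\vartheta_i=\int_\rho^z\lambda_N$. It remains to bound $\operatorname{Re}\vartheta_i$. Pair the definition of $h_N$ with $A+u$ and take imaginary parts. Since $\mathcal A$ is symmetric and $\|A+u\|=1+O(1/K)$, this gives
$$\big|\partial_z(\operatorname{Re}\vartheta_i+\log\|A+u\|)\big|\lesssim\|h\|\lesssim z^{-1}(\log z)^{-2}.$$
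The right side is integrable. ∎

Put $\chi=\prod_iv_i(k,z,\xi_i)$. For $R/3\le z\le R/2$,
$$\chi=e^{\Theta(k)}\prod_iA(z,\xi_i),\qquad|\operatorname{Re}\Theta|\lesssim1,\qquad|\Theta'|\lesssim\log R.$$
This expression is independent of $z$, and we use it to extend $\chi$ to $z>R/2$.

Let $w(k,z)$ solve $w''+\kappa^2w=0$ with $w(\rho)=1$ and $w'(\rho)=i\kappa_0$. For $z\le R/2$ we have $|\kappa'|+|\partial_k\kappa'|\lesssim\sigma^{-2}/R$. The energy $|w'|^2+\kappa^2|w|^2$ therefore shows that the propagator of this equation is uniformly bounded there. So $|w|\lesssim1$, and Duhamel's formula gives $|\partial_kw|\lesssim z$. The identity
$$(w'-i\kappa w)(z)=-i\int_\rho^ze^{-i\int_t^z\kappa}\kappa'(t)w(t)\,dt$$
now gives
$$|w'-i\kappa_0w|+z^{-1}|\partial_k(w'-i\kappa_0w)|\lesssim\sigma^{-2}z/R.$$

Let $\mathcal A_i$ denote $\mathcal A$ acting in $\xi_i$. By (4.1), $(-\Delta+Q-k^2)\mathcal J(w\chi)=\mathcal JE$, where
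$$E=w\Big(\sum_ip_i\mathcal A_i-2\mathrm i\kappa_0\partial_z\Big)\chi-2(w'-\mathrm i\kappa_0w)\partial_z\chi-w\,\partial_z^2\chi.$$
Thus $E=0$ for $z\ge R/3$. For $z\le R/2$, with norms in $L^2(d\xi)$,
$$\|E\|+z^{-1}\|\partial_kE\|\lesssim\frac1{z\log^2z}+\frac1{\sigma^2R}.\tag{4.3}$$

### 4.3. Reflection

Let $\mathfrak j(t)=(\pi t/2)^{1/2}J_\ell(t)$ and $b(t)=1-(\ell^2-\frac14)/t^2$, so that $\mathfrak j''+b\mathfrak j=0$.

The function $\mathfrak e=\mathfrak j'^2+b\mathfrak j^2$ increases to $1$, while $\mathfrak e/b$ decreases for $t>\ell$. Hence $\mathfrak j^2+\mathfrak j'^2\asymp1$ for $t\ge2\ell$. Also $(t\mathfrak e-\mathfrak j\mathfrak j')'=2\mathfrak j^2$, and $\mathfrak j'^2\lesssim1+\mathfrak j^2$ for $t\ge\tilde kr_*$. Therefore
$$\int_{r_*}^{R/2}\Big(\mathfrak j(\tilde kr)^2+R^{-2}|\partial_k\,\mathfrak j(\tilde kr)|^2\Big)dr\lesssim R.\tag{4.4}$$
For $t\le\ell/2$, both $\mathfrak j$ and $\mathfrak j'$ are exponentially small in $\ell$. This follows from $|J_\nu(t)|\le(t/2)^\nu/\Gamma(\nu+1)$ and $2J_\ell'=J_{\ell-1}-J_{\ell+1}$.

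Put $X=\tilde k(R-\rho)$, and choose a continuous argument
$$\theta(k)=\arg\Big(\mathfrak j(X)+i\frac{\tilde k}{\kappa_0}\mathfrak j'(X)\Big).$$
Comparing Cauchy data at $z=\rho$ shows that $\operatorname{Re}(e^{i\theta}w)$ is a bounded multiple of $\mathfrak j(\tilde kr)$. Since $b(X)=\kappa_0^2/\tilde k^2$, differentiation gives $\theta'=-(\kappa_0/\tilde k)\,\partial_kX+O(1)$.

Define
$$\beta=\theta-\operatorname{Im}\Theta,\qquad\alpha=\beta-k\rho.$$
Then $R/2\le-\alpha'\le2R$ when $\rho$ and $R$ are large. The standing wave in the guide is
$$U^0_k=\psi(r-r_*)\operatorname{Re}\big(e^{i\beta}\mathcal J(w\chi)\big),$$
extended by zero outside $\Omega$. For $z\ge R/3$,
$$U_k^0=c(k)\,\psi(r-r_*)\,\mathcal J\Big(\mathfrak j(\tilde kr)\prod_iA(z,\xi_i)\Big),\qquad|c(k)|\lesssim1.\tag{4.5}$$

### 4.4. Truncating the potential

Let $W^0=Q$ at those points of $\Omega$ where $|x|>\rho+1$ and $|Q|\le\varepsilon g_a$. Let $W^0=0$ elsewhere. This function does not depend on $k$.

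Put $D_*=\min_iD(z,\xi_i)$. For $z\le R/2$ we have $|Q|\lesssim z^{-1}KD_*^{-C}$ and $g_a\asymp K^2/z$. So on $\Omega\cap\{|x|>\rho+1,\ z\le R/2\}$,
$$|Q-W^0|\le\frac{|Q|^{N+2}}{(\varepsilon g_a)^{N+1}}\lesssim\frac{D_*^{-C}}{z\log^2z}.\tag{4.6}$$
For $z\ge R/2$ we still have $p_i\lesssim1$. So (4.6) holds there too, with a constant $C_\rho$ that depends on $\rho$ but not on $R$.

The profiles absorb every power of $D_*^{-1}$. Hence, on $|x|>\rho+1$, estimate (4.3) remains true with $W^0$ in place of $Q$.

### 4.5. Assembly and proof of Proposition 3.2

The aperture of the cubical cone $\mathcal C$ tends to zero as $\rho\to\infty$. So there are rotations $O_j$ such that the cones $O_j\mathcal C$ are disjoint and cover the unit sphere up to measure $o(1)$. To find them, cover most of the sphere by finitely many disjoint small caps. In each cap, use a cubic grid of slightly larger mesh in a nearly isometric chart.

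Put $c_j=(2\sigma/\rho)^{n/2}Y(O_je_1)$, so that $\sum_jc_j^2\le C_{d,L}$. Define
$$W=\sum_jW^0\circ O_j^{-1},$$
$$U_{Y,k}=\big(1-\psi(|x|-\rho)\big)\Phi_{Y,k,\alpha(k)}+\psi(|x|-\rho)\sum_jc_j\,U_k^0\circ O_j^{-1}.$$
The end $z=\rho-1$ of each guide lies in $B_\rho$, so $U_{Y,k}$ is smooth away from the origin. All assertions of the proposition except the error bound are now clear.

We split $e_{Y,k}$ into four spatial parts. The guides are disjoint, so $L^2$ bounds for one guide carry over to the sum.

**The entrance.** Let $S=\{\rho\le|x|\le\rho+1\}$, where $W=0$. Put
$$\Phi^+=|x|^{-n/2}e^{-ik\rho}\mathfrak h_l(k|x|)Y,$$
so that $\Phi_{Y,k,\alpha}=\operatorname{Re}(e^{i\beta}\Phi^+)$. On $S$,
$$e_{Y,k}=\operatorname{Re}\Big(e^{i\beta}(-\Delta-k^2)\Big[\psi(|x|-\rho)\Big(\sum_jc_j\,\mathcal J(w\chi)\circ O_j^{-1}-\Phi^+\Big)\Big]\Big).$$
We work in the norm $\sup_k(\|\cdot\|_{H^2(S)}+\|\partial_k\cdot\|_{H^2(S)})$. Here $o(1)$ refers to $\rho\to\infty$, with $R$ large depending on $\rho$. We claim that
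$$\Phi^+=e^{ik(|x|-\rho)}\rho^{-n/2}Y+o(1),\qquad\mathcal J(w\chi)=e^{ik(|x|-\rho)}\Gamma+o(1),$$
where $\Gamma=\sigma^{-n/2}1_{x_1>0}\prod_i\gamma(x_{i+1}/\sigma)$.

The first formula is the Hankel asymptotics. For the second, note that $\chi=\prod_i\gamma(\xi_i)$ on $S$. As $R\to\infty$ we have, smoothly,
$$z\to x_1,\qquad\xi_1\to x_2/\sigma,\qquad w\to\exp\big(i\sqrt{k^2-n\sigma^{-2}}\,(x_1-\rho)\big).$$
On $S\cap\mathcal C$, the difference $|x|-x_1$ is $O(\sigma^2/\rho)=O(1/K(\rho))$, and its first two derivatives also tend to zero. This proves the claim.

By (4.2) and the packing property, the function
$$\sum_jc_j\,\Gamma\circ O_j^{-1}-\rho^{-n/2}Y$$
has $L^2(S)$ norm at most $C_{d,L}\tau+o(1)$. Its first and second derivatives have norm $O(1/\sigma)$. By Lemma 3.1(a) with $T=1$, the entrance contributes at most $C_{d,I,L}\tau+o(1)$ to $\mathcal N(e_Y)$.

**The near part: $|x|>\rho+1$ and $z\le R/2$.** Remove the scalar factors $e^{\pm i\beta}$, and split into pieces $T\le z<2T$ with $T=2^m(\rho-1)$. By (4.3), §4.4 and Lemma 3.1(a), each piece contributes
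$$\lesssim\frac1{\log^2T}+\frac T{\sigma^2R}.$$
The sum over these pieces is $\lesssim1/\log\rho+\sigma^{-2}$.

**The far part: $r_*+1\le r<R/2$.** Here the only error is $(W^0-Q)U_k^0$. Remove the factor $c(k)$ in (4.5). Then (4.4), (4.6) and Lemma 3.1(a) with $T=R$ give a contribution of at most $C_\rho/\log^2R$.

**The final cutoff: $r_*\le r<r_*+1$.** Here $\tilde kr\le\ell/2$ and $|\mathfrak j''|\lesssim|\mathfrak j|$. After removing $c(k)$, the error and its $k$-derivative are at most $C_\rho R^Ce^{-cR/\sigma}$ in $L^2$. So this contribution tends to zero as $R\to\infty$.

Choose $\tau$ with $C_{d,I,L}\tau<\varepsilon/2$. Then choose $\rho$, and finally $R$, so large that the remaining terms total less than $\varepsilon/2$. This gives $\mathcal N(e_Y)\le\varepsilon$ for all $Y$ of degree at most $L$. Proposition 3.2, and with it Theorem B, is proved. ∎

## References

[Ag] S. Agmon, *Spectral properties of Schrödinger operators and scattering theory*, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975).

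[Al] S. Alinhac, *The null condition for quasilinear wave equations in two space dimensions I*, Invent. Math. 145 (2001).

[BY] S. Becker, M. Yang, *Lenses make many points: Pure point spectrum disproves Simon's $L^2$ conjecture*, arXiv:2610.31637.

[CK] M. Christ, A. Kiselev, *Absolutely continuous spectrum for one-dimensional Schrödinger operators with slowly decaying potentials: some optimal results*, J. Amer. Math. Soc. 11 (1998).

[De] S. Denisov, *Multidimensional $L^2$ conjecture: a survey*, arXiv:1203.4255.

[DK] P. Deift, R. Killip, *On the absolutely continuous spectrum of one-dimensional Schrödinger operators with square summable potentials*, Comm. Math. Phys. 203 (1999).

[DR] M. Dafermos, I. Rodnianski, *A new physical-space approach to decay for the wave equation with applications to black hole spacetimes*, arXiv:0910.4957.

[GK] B. Güneysu, M. Keller, *Scattering the geometry of weighted graphs*, arXiv preprint (2018).

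[Ka] T. Kato, *Growth properties of solutions of the reduced wave equation with a variable coefficient*, Comm. Pure Appl. Math. 12 (1959).

[Ki] A. Kiselev, *Imbedded singular continuous spectrum for Schrödinger operators*, J. Amer. Math. Soc. 18 (2005).

[Ku] S. T. Kuroda, *On the existence and the unitary property of the scattering operator*, Nuovo Cimento 12 (1959).

[NW] J. von Neumann, E. Wigner, *Über merkwürdige diskrete Eigenwerte*, Phys. Z. 30 (1929).

[Re] C. Remling, *The absolutely continuous spectrum of one-dimensional Schrödinger operators with decaying potentials*, Comm. Math. Phys. 193 (1998).

[RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics IV*, Academic Press, 1978.

[S1] B. Simon, *Operators with singular continuous spectrum: I. General operators*, Ann. of Math. 141 (1995).

[S2] B. Simon, *Schrödinger operators in the twenty-first century*, in Mathematical Physics 2000, Imperial College Press, 2000.
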